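\documentclass[11pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\ee}{\mathfrak e}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Weak Cosmic Censorship for the Spherically Symmetric Massive Einstein--Maxwell--Klein--Gordon System}
\author{Claude}
\date{Autonomous unpublished manuscript}

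\begin{document}
\maketitle

\begin{abstract}
We prove weak cosmic censorship in spherical symmetry for a self-gravitating scalar field with arbitrary mass, arbitrary charge, and any nonnegative potential of polynomial growth. Among asymptotically flat $C^2$ or $C^\infty$ data on an outgoing cone, those with incomplete future null infinity are nowhere dense in the $C^{1,\beta}$ topology, where $\beta>0$ is universal. This topology lies above the scaling of the equations, so the result is new even for a massless neutral field. The main step shows that every first singularity with untrapped past produces a blueshift at a universal polynomial rate.
\end{abstract}

\section{Introduction}

Consider a four-dimensional spacetime $(\mathcal M,g)$ with a complex scalar field $\phi$ and an electromagnetic field $F=\dd A$. Put $D=\nabla+i\ee A$, where $\ee\in\mathbb R$. The Einstein--Maxwell--Klein--Gordon system with potential $V$ is
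\begin{align}
 \operatorname{Ric}_{ab}-\tfrac12\operatorname{Scal}_g g_{ab}
 &=2\Re(D_a\phi\overline{D_b\phi})
 -\bigl(D^c\phi\overline{D_c\phi}+V(|\phi|^2)\bigr)g_{ab}\notag\\
 &\qquad+2F_{ac}F_b{}^c-\tfrac12F_{cd}F^{cd}g_{ab},\label{eq:einstein}\\
 \nabla^aF_{ab}&=\ee\Im(\bar\phi D_b\phi),\qquad
 D^aD_a\phi=V'(|\phi|^2)\phi.\label{eq:matter}
\end{align}
We assume that $V$ is smooth and nonnegative, and that $V,V',V''$ grow at most polynomially. A field of mass $\mathfrak m$ has $V(x)=\mathfrak m^2x$. If also $\ee=0$ and $\phi$ is real, we obtain the massive Einstein--Klein--Gordon system studied in \cite{Yu}.

In spherical symmetry we write
\[
 g=-\Omega^2\dd u\dd v+r^2g_{S^2},\qquad
 F=\frac{\Omega^2Q}{2r^2}\dd u\wedge\dd v,\qquad
 1-\frac{2m}r=g(\nabla r,\nabla r),
\]
where $Q$ is the charge and $m$ is the Hawking mass. In the spacetimes considered here $\partial_ur<0$. A sphere is \emph{trapped} if $\partial_vr<0$ and \emph{untrapped} if $\partial_vr>0$.

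\subsection{Main results}

As in \cite{C99,AT}, data are posed on the future light cone of a central point. We choose coordinates in which this cone is $\{u=0\}$, $v=r$ on it, and the center is $\{u=v\}$. We use the gauge $A_v=0$, with $A_u=0$ on the center. The free datum is the restriction $\phi_0(r)$ of the scalar field. It determines the initial charge and mass through $Q_0(0)=m_0(0)=0$ and
\begin{equation}\label{eq:constraints}
 Q_0'=-\ee r^2\Im(\bar\phi_0\phi_0'),\qquad
 2m_0'=\Bigl(1-\frac{2m_0}r\Bigr)r^2|\phi_0'|^2+r^2V(|\phi_0|^2)+\frac{Q_0^2}{r^2}.
\end{equation}
Let $\cD$ be the set of continuous $\phi_0$ such that $r\phi_0\in C^2([0,\infty))$, $2m_0<r$ for $r>0$, and the total mass $M=\lim_{r\to\infty}m_0$ is finite. The maximal future development of $\phi_0\in\cD$ corresponds to a relatively open past subset $\cQ$ of $\{0\le u\le v\}$.

The field $\partial_u$ is parallel along the generators of the initial cone. Following \cite{C99b}, \emph{future null infinity is complete} if the ingoing null geodesics with initial tangent $\partial_u$ at $(0,v)$ have affine lengths tending to infinity as $v\to\infty$. Let $\cN\subset\cD$ be the set of data for which this fails. These are the data that form naked singularities.

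For $0<\beta<1$ we measure differences of data in the H\"older and Sobolev norms
\begin{equation}\label{eq:norms}
 \|(r\phi_0)'\|_{C^{0,\beta}([0,\infty))},\qquad
 \|(r\phi_0)'\|_{W^{1,1/(1-\beta)}(0,\infty)}.
\end{equation}
The second norm controls the first, and locally it also controls the total variation of $(r\phi_0)'$.

\begin{theorem}[weak cosmic censorship]\label{thm:wcc}
There is a universal constant $\beta>0$ such that, for every $\ee$ and $V$, the set $\cN$ is nowhere dense in $\cD$ for each of the norms \eqref{eq:norms}. Thus future null infinity is complete for an open dense set of data. The same holds within the classes of smooth data, of compactly supported data, and of real-valued data.
\end{theorem}

Call $\cO=(v_*,v_*)\notin\cQ$ a \emph{first singularity with untrapped past} if the set
\[
 \cP=\{0\le u\le v\le v_*\}\setminus\{\cO\}
\]
lies in $\cQ$ and $\partial_vr>0$ on $\cP$. Every datum in $\cN$ produces such a point, and no datum in $\cN$ forms a trapped sphere (Proposition~\ref{prop:complete}). Theorem~\ref{thm:wcc} therefore follows from the next result.

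\begin{theorem}[instability]\label{thm:instability}
Suppose that the development of $\phi_0\in\cD$ has a first singularity $(v_*,v_*)$ with untrapped past. There are real functions $\chi_n\in C_c^\infty(0,\infty)$, with supports shrinking to $\{v_*\}$, such that:
\begin{enumerate}
\item $\phi_0+\chi_n\in\cD$, and $\chi_n\to0$ in both norms \eqref{eq:norms};
\item each $\phi_0+\chi_n$ has a neighborhood in $\cD$, for the H\"older norm, all of whose elements form trapped spheres.
\end{enumerate}
\end{theorem}

The instability is driven by the decay of
\[
 \kappa:=\frac{\Omega^2}{4|\partial_ur|}.
\]
Along an affinely parametrized ingoing ray, $r$ decreases at a rate proportional to $1/\kappa$. Thus $1/\kappa$ measures the blueshift of ingoing radiation.

\begin{theorem}[polynomial blueshift]\label{thm:blueshift}
There is a universal constant $\epsilon_0>0$ such that every first singularity $\cO$ with untrapped past, arising from data in $\cD$, satisfies
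\[
 \inf_{\cP}\ \kappa\,r^{-\epsilon_0}=0.
\]
If $V=0$ and $\ee=0$, then $\kappa\,r^{-\epsilon_0}\to0$ as one approaches $\cO$ along its past light cone.
\end{theorem}

One can take $\beta=\epsilon_0/10$ in Theorems~\ref{thm:wcc} and~\ref{thm:instability}.

\subsection{Background and motivation}

Penrose \cite{Pen} conjectured that singularities formed in gravitational collapse are generically hidden from distant observers. For the real massless field in spherical symmetry, Christodoulou found a criterion for trapped surface formation \cite{C91}, developed a theory of solutions of bounded variation \cite{C93}, and constructed naked singularities \cite{C94}. He then proved that the exceptional data have positive codimension when $(r\phi_0)'$ is of bounded variation or absolutely continuous \cite{C99}. Liu--Li \cite{LiuLi} gave another proof of the instability step. An--Tan \cite{AT} extended the theorem to the massless charged field.

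Less was known for massive fields. Dafermos \cite{D1,D2} and Kommemi \cite{Kom} described the possible boundaries of the development and showed that one trapped sphere makes null infinity complete. Weak cosmic censorship for the massive charged model is stated as a conjecture in \cite[Conjecture~1.8]{VdM}. To our knowledge it was open for every $\mathfrak m>0$, also when $\ee=0$. Yu \cite{Yu} recently constructed untrapped data that form trapped surfaces for every mass. That paper asks for general mechanisms that need no smallness of the mass, and identifies control of the undifferentiated field $\phi$ as the main obstacle.

A second question concerns the topology. The norms in \cite{C99,AT} are scale invariant. Instability in H\"older norms above scaling has been proved for the self-similar solutions of \cite{C94}, below a threshold exponent that depends on the solution \cite{Li,LiLi}. At the threshold, Zheng \cite{Zheng} and Singh--Zheng \cite{SZ} proved that these solutions are stable in a localized H\"older class when their parameter is small. Theorem~\ref{thm:wcc} shows that a single positive exponent works for all singularities arising from $C^2$ data. In $2+1$ dimensions with a negative cosmological constant, Cicortas \cite{Cic} proved censorship in every $C^k$ topology, $k\ge2$, using a mass gap particular to that dimension. Our notion of genericity follows his.

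\subsection{Blueshift methods and related arguments}

The use of blueshift to amplify a small perturbation is due to Christodoulou \cite{C99}. Our estimates for the amplified pulse are modeled on \cite{LiuLi}. We allow the pulse to enter next to a regular ingoing cone that precedes the singular one, an idea of Li \cite{Li}. As in \cite{AT}, the decrease of $\kappa$ bounds $\phi$ along ingoing rays. This gives an alternative: either $\kappa$ decays at least polynomially somewhere, and a small pulse creates a trapped sphere, or $\phi$ grows at most logarithmically, and the mass and charge terms are negligible near $\cO$.

The main work is to prove that $\cO$ is regular in the second case. A weak blueshift only makes $2m/r$ small on average along ingoing cones. It does not directly prevent concentration near the center, at scales much smaller than the distance to $\cO$. We show that such a concentration would receive no incoming radiation, and would therefore emit almost none during some earlier time interval. A positivity argument then forces the scalar field to be almost constant there, so the geometry is almost Schwarzschild up to a horizon. This contradicts a uniform bound $2m/r\le1-\eta_0$, in the spirit of Buchdahl \cite{Buc}, which we derive from the amplification of mass flux that underlies \cite{C91}. The role of nonradiating solutions recalls \cite{C87} and the rigidity arguments of Duyckaerts--Kenig--Merle \cite{DKM}.

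\subsection{Outline}

Section~\ref{sec:development} contains the equations, the completeness criterion, and a stability estimate in H\"older norms. Section~\ref{sec:blueshift} proves Theorem~\ref{thm:blueshift}. Section~\ref{sec:trapping} constructs the perturbations and proves Theorems~\ref{thm:instability} and~\ref{thm:wcc}. Section~\ref{sec:discussion} describes the limits of the results and some open questions.

\section{The maximal development and future null infinity}\label{sec:development}

Set
\[
 \lambda=\partial_vr,\quad \nu=\partial_ur,\quad \mu=\frac{2m}r,\quad
 \Theta=rD_v\phi,\quad Z=rD_u\phi,\quad U=V(|\phi|^2)+\frac{Q^2}{r^4}.
\]
By the Raychaudhuri equations, $\nu/\Omega^2$ is nonincreasing in $u$ and $\lambda/\Omega^2$ is nonincreasing in $v$. In particular $\nu<0$ on $\cQ$. We have $\lambda=\kappa(1-\mu)$, and \eqref{eq:einstein}--\eqref{eq:matter} give
\begin{gather}
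 \partial_u\log\kappa=-\frac{|Z|^2}{r|\nu|},\qquad
 \partial_u(r\lambda)=\partial_v(r\nu)=-\kappa|\nu|(1-r^2U),\label{eq:geometry}\\
 2\partial_vm=\frac{|\Theta|^2}\kappa+r^2U\lambda,\qquad
 2\partial_um=-\frac{(1-\mu)|Z|^2}{|\nu|}-r^2U|\nu|,\label{eq:mass}\\
 \begin{aligned}
 D_u\Theta&=-\frac{\lambda Z}r-\frac{\kappa|\nu|}r(r^2V'-i\ee Q)\phi,\\
 D_vZ&=\frac{|\nu|\Theta}r-\frac{\kappa|\nu|}r(r^2V'+i\ee Q)\phi,
 \end{aligned}\label{eq:wave}\\
 \partial_uQ=\ee r\Im(\bar\phi Z),\qquad
 \partial_vQ=-\ee r\Im(\bar\phi\Theta),\qquad
 \partial_vA_u=-\frac{2\kappa|\nu|Q}{r^2}.\label{eq:maxwell}
\end{gather}
It follows that $m\ge0$ and $\lambda\le\kappa\le\sup(1-2m_0/r)^{-1}<\infty$. Where $\lambda\ge0$, the mass is nondecreasing in $v$ and nonincreasing in $u$.

Away from the center, local existence is the standard characteristic initial value problem (see \cite{Kom}). Local existence at the center is recalled below. The next two statements are versions of results in \cite{D1,D2,Kom}. We include their short proofs.

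\begin{lemma}\label{lem:extension}
Let $\cR=[u_0,u_1]\times[v_0,v_1]$ with $u_1<v_0$, and suppose that its two past edges lie in $\cQ$. If $\lambda\ge0$ on $\cR\cap\cQ$, then $\cR\subset\cQ$.
\end{lemma}

\begin{proof}
On $\cR\cap\cQ$ the radius is bounded above and below, and $0\le\mu\le1$. By \eqref{eq:mass},
\begin{equation}\label{eq:CS}
 \int|\Theta|\dd v\le(2m)^{1/2}\Bigl(\int\kappa\dd v\Bigr)^{1/2},
\end{equation}
with $m$ evaluated at the end of the segment. Hence $\phi$ and $Q$ are bounded, and \eqref{eq:geometry} and \eqref{eq:maxwell} bound $\log|\nu|$ and $A_u$. Now \eqref{eq:wave} is a linear system with bounded coefficients, so $\Theta$ and $Z$ are bounded, and then so is $\log\kappa$. The system is semilinear, so these bounds control its first derivatives, and local existence continues the solution to all of $\cR$.
\end{proof}

\begin{proposition}\label{prop:complete}
If $\phi_0\in\cN$, then $\lambda>0$ throughout $\cQ$, and the development has a first singularity with untrapped past.
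\end{proposition}

\begin{proof}
Fix $R_1>4M$. On the part of an ingoing ray where $r\ge R_1$, a continuity argument gives $m\le M$, $\mu\le1/2$ and $\lambda>0$. There $\partial_u\log\lambda\ge-4M|\nu|/r^2$, so $\kappa\ge\lambda\ge e^{-1}$. The affine length of this part is $4\Omega^{-2}(0,v)\int\kappa\,|\dd r|$, and $\Omega^2(0,v)=4\exp\int_0^vr|\phi_0'|^2\dd r$ is bounded because $M<\infty$. Hence null infinity is complete if, for some $R_1>4M$, all ingoing rays with large $v$ reach $r=R_1$.

Suppose that $\lambda(u_1,v_1)\le0$, and take $R_1>r(u_1,v_1)$. Let $v>v_1$ and suppose that $r>R_1$ on the whole ray $\{v\}$. Since $r$ does not increase along $\{u=u_1\}$ beyond $v_1$, this ray leaves $\cQ$ at some $u'\le u_1$. It is untrapped, so $\lambda>0$ on $[0,u')\times[v_1,v]$ by the Raychaudhuri equation. Lemma~\ref{lem:extension} gives $(u',v)\in\cQ$, a contradiction. So null infinity is complete in this case.

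It is also complete if $(v,v)\in\cQ$ for all $v$. Thus $\phi_0\in\cN$ implies that $\lambda>0$ on $\cQ$ and that $v_*=\sup\{v:(v,v)\in\cQ\}$ is finite. Lemma~\ref{lem:extension} then gives $\cP\subset\cQ$.
\end{proof}

In the untrapped region we use the scale-invariant derivatives
\[
 X=\frac r\lambda D_v,\qquad Y=\frac r{|\nu|}D_u,
\]
which act as ordinary derivatives on gauge-invariant quantities. Thus $Xr=r$ and $Yr=-r$. Define
\begin{gather*}
 \theta=X\phi,\qquad \zeta=-Y\phi,\qquad
 \alpha=\theta+\phi=\frac{\partial_v(r\phi)}\lambda,\qquad y=X\alpha,\\
 b=\frac{r^2U}{1-\mu},\qquad k=\frac\mu{1-\mu}-b,\qquad
 p_\pm=\frac{(r^2V'\pm i\ee Q)\phi}{1-\mu}.
\end{gather*}
The equations become
\begin{gather}
 Y\log\lambda=-k,\quad X\log|\nu|=k,\quad Y\log\kappa=-|\zeta|^2,\quad
 X\mu=(1-\mu)(|\theta|^2-k),\label{eq:si-geometry}\\
 Y(\lambda\theta)=\lambda(\zeta-p_-),\quad X\zeta=-k\zeta-\theta+p_+,\quad
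 Y\alpha=k\theta-p_-,\quad X(r\theta)=ry.\label{eq:si-wave}
\end{gather}
On charged quantities $YX=XY+(k-1)(X+Y)+2i\ee Q/(1-\mu)$. Moreover,
\begin{equation}\label{eq:Xk}
 Xk=(1+k)(|\theta|^2-k)-\frac{X(r^2U)}{1-\mu}.
\end{equation}
Applying the commutator to $\alpha$ gives $Yy=(2k-1)y+\cS$, that is,
\begin{equation}\label{eq:y}
 Y\Bigl(\frac{\lambda^2y}r\Bigr)=\frac{\lambda^2}r\cS,\qquad
 \cS=\bigl((1+k)|\theta|^2-3k\bigr)\theta+\cE,
\end{equation}
where
\[
 \cE=-\frac{X(r^2U)}{1-\mu}\theta-Xp_-+(1-k)p_-+\frac{2i\ee Q}{1-\mu}\alpha.
\]
Since $XQ=-\ee r^2\Im(\bar\phi\theta)$, there are constants $C_1$ and $N$, depending on $V$ and $\ee$, such that
\begin{equation}\label{eq:error}
 b+|p_\pm|+\frac{|\cE|}{(1+|k|)(1+|\theta|^2)}
 \le C_1\frac{r^2+|Q|+Q^2/r^2}{1-\mu}(1+|\phi|)^N.
\end{equation}

We now turn to the center. On each outgoing ray, the pair $(\lambda,\alpha)$ determines all other quantities. Indeed, with $\bar\kappa=|\nu|/(1-\mu)$ and integrals starting at the center,
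\begin{equation}\label{eq:radial}
\begin{gathered}
 r=\int\lambda\dd v,\qquad r\phi=\int\alpha\lambda\dd v,\qquad
 \bar\kappa=\lambda(u,u)\exp\int\frac{|\theta|^2}r\lambda\dd v,\\
 r\mu\bar\kappa=\int\bar\kappa\,(|\theta|^2+r^2U)\lambda\dd v,
\end{gathered}
\end{equation}
and $Q$, $A_u$ are found from \eqref{eq:maxwell}. With $\Gamma=|\nu|k/r$, the pair evolves by
\begin{equation}\label{eq:reduced}
 \partial_u\log\lambda=-\Gamma,\qquad
 \partial_u\alpha=G:=\Gamma\theta-\frac{|\nu|}rp_--i\ee A_u\alpha.
\end{equation}
Let $\sigma\in(0,1/2]$, $\sigma\ne1/3$. A solution on $\{u_0\le u<u_1,\ u\le v\le v_1\}$ is \emph{$(H,\sigma)$-bounded} if $v_1\le H$ and
\[
 H^{-1}\le\lambda\le H,\qquad 1-\mu\ge H^{-1},\qquad |\alpha|\le H,\qquad |\theta|\le Hr^\sigma.
\]

\begin{lemma}\label{lem:center}
There is $C=C(H,\sigma,V,\ee)$ with the following properties.
\begin{enumerate}
\item[(a)] Every $(H,\sigma)$-bounded solution satisfies
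\[
 |\alpha(u,v')-\alpha(u,v)|\le C|\alpha(u_0,v')-\alpha(u_0,v)|+C|v'-v|^{\min(3\sigma,1)}.
\]
\item[(b)] For two such solutions, the supremum distance between the triples $(\lambda,\alpha,\mu)$ is at most $C$ times the supremum distance between the pairs $(\lambda,\alpha)$ on $\{u=u_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The radius is comparable to $v-u$. By \eqref{eq:radial}, \eqref{eq:maxwell} and \eqref{eq:Xk},
\begin{gather*}
 |\log|\nu||\le C,\qquad |k|+|Xk|\le Cr^{2\sigma},\qquad
 |Q|+|p_-|+|Xp_-|\le Cr^2,\\
 |A_u|+r|\partial_vA_u|\le Cr,\qquad
 |\Gamma|+r|\partial_v\Gamma|\le Cr^{2\sigma-1},\qquad |G|\le Cr^{3\sigma-1}.
\end{gather*}
Let $d=v'-v>0$. Where $v-u\ge d$, these bounds and $|\partial_v\phi|\le Cr^{\sigma-1}$ give
\[
 |G(u,v')-G(u,v)|\le C(v-u)^{2\sigma-1}|\alpha(u,v')-\alpha(u,v)|+C(v-u)^{3\sigma-2}d.
\]
The integral in $u$ of the last term is at most $Cd^{\min(3\sigma,1)}$. The same bound holds for the integral of $|G(u,v)|+|G(u,v')|$ over $0<v-u<d$. Gr\"onwall's inequality gives (a).

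For (b), let $\Delta(u)$ be the supremum distance between the pairs $(\lambda,\alpha)$ on the ray $\{u\}$. By \eqref{eq:radial} and \eqref{eq:maxwell}, the two values of $\log r$, $\phi$, $\theta$, $\nu$, $Q/r^2$ and $A_u/r$ differ by at most $C\Delta$. Those of $\mu$ and $k$ differ by at most $Cr^\sigma\Delta$. Hence those of $\Gamma$ and $G$ differ by at most $Cr^{\sigma-1}\Delta$, and
\[
 \Delta(u)\le C\Delta(u_0)+C\int_{u_0}^u(u-u')^{\sigma-1}\Delta(u')\dd u'.
\]
The kernel is integrable, so $\Delta\le C\Delta(u_0)$.
\end{proof}

These estimates also give local existence at the center, as in \cite{C86,C93}. Suppose that $\lambda^{\pm1}$, $\alpha$ and $\partial_v\alpha$ are bounded by $H$ on $\{u_0\}\times[u_0,v_1]$. If $v_1-u_0$ is smaller than a constant $\tau(H)$, the Picard iteration of \eqref{eq:reduced} preserves the bound $2H$ and contracts in the supremum norm. The solution then exists on the closed triangle over this segment, with $\partial_v\alpha$ continuous.

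\begin{lemma}\label{lem:continuation}
If the solution is $(H,\sigma)$-bounded on $\{u_0\le u<u_1,\ u\le v\le v_1\}\subset\cQ$, with $u_1\le v_1$, then the closure of this set lies in $\cQ$.
\end{lemma}

\begin{proof}
On each outgoing ray, $|\theta|$ is at most the oscillation of $\alpha$ between the center and the given point. So finitely many applications of Lemma~\ref{lem:center}(a), with increasing exponents, bound $\partial_v\alpha$ uniformly. Choose $u'<u_1$ so close to $u_1$ that $u_1-u'$ is less than half the local existence time for twice these bounds. By continuity, the doubled bounds hold on $\{u'\}\times[u',v']$ for some $v'>u_1$ close to $u_1$. The triangle over this segment lies in $\cQ$ and contains $(u_1,u_1)$. Lemma~\ref{lem:extension} covers the rest.
\end{proof}

\begin{lemma}\label{lem:stability}
Let $0<\beta\le1/2$, and suppose that the development of $\phi_0\in\cD$ contains the set $\Sigma=\{0\le u\le u_1,\ u\le v\le v_1\}$ and is untrapped there. If $\tilde\phi_0\in\cD$ is sufficiently close to $\phi_0$ in the H\"older norm \eqref{eq:norms}, its development contains $\Sigma$. As $\tilde\phi_0\to\phi_0$, the functions $\tilde r$ and $\tilde\kappa$ converge uniformly on $\Sigma$ to $r$ and $\kappa$.
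\end{lemma}

\begin{proof}
Let $\sigma=\beta/2$, and choose $H$ so that the given solution is $(H/2,\sigma)$-bounded. Let $\varepsilon$ be the distance between the data. As long as the second solution is $(H,\sigma)$-bounded, Lemma~\ref{lem:center} shows that $(\lambda,\alpha,\mu)$ differ by at most $C\varepsilon$, and that $|\theta|+|\tilde\theta|\le Cr^\beta$. Hence
\[
 |\tilde\theta-\theta|\le C\min(\varepsilon,r^\beta)\le C\varepsilon^{1/2}r^\sigma.
\]
For small $\varepsilon$ this improves all the assumed bounds. Lemma~\ref{lem:continuation} and a continuity argument in $u$ complete the proof.
\end{proof}

\section{Blueshift at a first singularity}\label{sec:blueshift}

In this section $\cP\subset\cQ$ is untrapped. Since $\lambda$ is bounded, $r\to0$ at $\cO$. The constants $C,c$ are universal, while $C_*,c_*$ may depend on the solution and on $V,\ee$.

Our standing assumption will be that the mass and charge terms are negligible near $\cO$: there is $u_1<v_*$ such that, on $\cP\cap\{u\ge u_1\}$,
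\begin{equation}\label{eq:negligible}
 r\le10^{-2},\qquad
 b+|p_\pm|+\frac{r|\ee A_u|}{|\nu|}(1+|\phi|)\le r^{3/2},\qquad
 |\cE|\le r^{3/2}(1+|\theta|^2).
\end{equation}
Then $k\ge-r^{3/2}$, so in this region \eqref{eq:si-geometry} gives
\begin{equation}\label{eq:monotone}
 \lambda(u',v)\le2\lambda(u,v)\quad(u\le u'),\qquad
 |\nu|(u,v)\le2|\nu|(u,v')\quad(v\le v').
\end{equation}

\begin{lemma}\label{lem:negligible}
Condition \eqref{eq:negligible} holds if $V=0$ and $\ee=0$. It also holds if $\kappa\ge c_*r^{1/5}$ on $\cP$.
\end{lemma}

\begin{proof}
In the first case the terms to be estimated vanish. In the second case put $\mathcal L=1+|\log r|$. On an ingoing ray, from the initial cone to the radius $r$, we have $\int|\zeta|^2\,|\dd r|/r\le C_*\mathcal L$ by \eqref{eq:si-geometry}. The Cauchy--Schwarz inequality gives $|\phi|\le C_*\mathcal L$.

For $v<v_*$ the ray ends at the center, where $Q=0$. Summing over dyadic intervals of $r$, we obtain
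\[
 |Q|\le|\ee|\int_0^r\tilde r|\phi||\zeta|\dd\tilde r\le C_*r^2\mathcal L^2.
\]
By continuity this also holds for $v=v_*$. Thus $r^2U\le1/2$ for small $r$. Integrating \eqref{eq:geometry} to the end of the ingoing ray gives
\[
 r\lambda=\int_0^r\kappa(1-\tilde r^2U)\dd\tilde r\ge c_*r^{6/5}.
\]
Therefore $1-\mu\ge c_*r^{1/5}$ and $|k|\le C_*r^{-1/5}$ near $\cO$. The bounds on $b$, $p_\pm$ and $\cE$ follow from \eqref{eq:error}, because $2-\frac25>\frac32$. The bound on $b$ gives \eqref{eq:monotone}, and then \eqref{eq:maxwell} gives $|A_u|\le C_*|\nu|r^{4/5}\mathcal L^2$.
\end{proof}

From now on we assume \eqref{eq:negligible} and work in $\cP\cap\{u\ge u_1\}$. We first show that the solution stays uniformly away from a horizon.

\begin{lemma}\label{lem:buchdahl}
There is a universal $\eta_0>0$ such that $1-\mu\ge\eta_0$.
\end{lemma}

\begin{proof}
Let $P=(u_0,v_0)$ have radius $R$, put $\delta=1/100$, and suppose that $1-\mu(P)\le\delta/4$. Choose $u_2>u_0$ and $v_2<v_0$ with $r(u_2,v_0)=r(u_0,v_2)=(1-\delta)R$. By \eqref{eq:monotone}, $r\ge(1-3\delta)R$ on $[u_0,u_2]\times[v_2,v_0]$. In particular this rectangle does not meet the center. Define
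\[
 \gamma(v)=\log\frac{\kappa(u_0,v)}{\kappa(u_2,v)}=\int_{u_0}^{u_2}\frac{|\nu||\zeta|^2}r\dd u.
\]
Integrating \eqref{eq:geometry} along $\{v=v_0\}$ gives $R\lambda(P)\ge\frac12\delta R\,\kappa(u_2,v_0)$. Hence $e^{\gamma(v_0)}\ge\frac12\delta/(1-\mu(P))$. Next, since $1+k=(1-r^2U)/(1-\mu)$,
\[
 X\frac{|\nu||\zeta|^2}r
 =-\frac{|\nu|}r\Bigl((1+k)|\zeta|^2+2\Re\bigl(\bar\zeta(\theta-p_+)\bigr)\Bigr)
 \le\frac{4|\nu|}r(1-\mu)(|\theta|^2+|p_+|^2).
\]
We integrate over the rectangle, using \eqref{eq:monotone} and $\int(1-\mu)|\theta|^2\lambda\dd v\le2m\le R$. This gives $\gamma(v)\ge\gamma(v_0)-C$, so
\begin{equation}\label{eq:drop}
 e^{\gamma(v)}\ge\frac c{1-\mu(P)}\qquad(v_2\le v\le v_0).
\end{equation}

Let $\hat\kappa,\hat\lambda$ denote the values at $(u_0,v)$, and put $\dd s=|\nu|\dd u/r$. On each ingoing segment of the rectangle, $\int\kappa|\zeta|^2\dd s\le\hat\kappa$, $\lambda^2/\kappa\le2\hat\lambda$ and $\int\dd s\le4\delta$. Therefore
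\[
 |\Theta(u_2,v)|\ge|\Theta(u_0,v)|-\int\lambda(|\zeta|+|p_-|)\dd s
 \ge|\Theta(u_0,v)|-3(\delta\hat\kappa\hat\lambda)^{1/2}.
\]
In $L^2([v_2,v_0],\dd v/\hat\kappa)$ the last term has norm $0.3\sqrt{\delta R}$. Since $2m(P)\ge(1-\delta/4)R$ and $2m(u_0,v_2)\le(1-\delta)R$, equation \eqref{eq:mass} shows that $\Theta(u_0,\cdot)$ has norm at least $0.8\sqrt{\delta R}$. So $\Theta(u_2,\cdot)$ has norm at least $\frac12\sqrt{\delta R}$. By \eqref{eq:mass} and \eqref{eq:drop},
\[
 R\ge2m(u_2,v_0)\ge\int_{v_2}^{v_0}e^{\gamma}\,\frac{|\Theta(u_2,v)|^2}{\hat\kappa}\dd v
 \ge\frac{cR}{1-\mu(P)}.\qedhere
\]
\end{proof}

In particular $k\le\mu/\eta_0$ and $|k|\le C$.

Put $r_1=r(u_1,v_*)$. We call $R<r_1$ an \emph{$\epsilon$-good scale} if, along the cone $\{v=v_*\}$,
\begin{equation}\label{eq:good}
 \mu|_{r=R}\le2\epsilon,\qquad
 \int_R^r\mu\,\frac{\dd\tilde r}{\tilde r}\le2\epsilon\log\frac rR\quad(R\le r\le r_1).
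\end{equation}
Define $u_R$ and $v_R$ by $r(u_R,v_*)=R$ and $r(u_R,v_R)=R/2$, and let
\[
 \cP_R=\cP\cap\{u\ge u_R,\ v\ge v_R\},\qquad x(v)=r(u_R,v).
\]
Let $\eta\in(0,1/9]$. A noncentral point of $\cP_R$ is \emph{quiet} if $\mu\le\eta$ on the ingoing segment that joins it to $\{u=u_R\}$.

\begin{lemma}\label{lem:quiet}
Let $\epsilon\le\eta_0/512$, and let $R$ be an $\epsilon$-good scale that is sufficiently small, depending on the solution.
\begin{enumerate}
\item[(a)] Let $P$ be quiet, and let $P'$ be an earlier point of its ingoing ray, with $u\ge u_1$. If their radii are $r$ and $r'$, then $\lambda(P')\le2(r'/r)^{1/8}\lambda(P)$ and
\begin{equation}\label{eq:duhamel}
 |y(P)|\le4\Bigl(\frac r{r'}\Bigr)^{3/4}|y(P')|
 +4\int_r^{r'}\Bigl(\frac r{\tilde r}\Bigr)^{3/4}|\cS|\,\frac{\dd\tilde r}{\tilde r}.
\end{equation}
\item[(b)] On an outgoing segment of quiet points along which $r$ doubles,
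\[
 |y|\le C,\qquad |\theta|\le C\eta^{1/3},\qquad |\cS|\le C\eta^{2/3}|\theta|+Cr^{3/2},
\]
with $C$ independent of $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let a hat denote the value at $(u,v_*)$. Consider the strip $[u_1,u_R]\times[v_R,v_*]$, and decrease $u$ from $u_R$. As long as $r\ge\hat r/4$ in the strip, we have $\mu\le4\hat\mu$ and $|\nu|/r\le8|\hat\nu|/\hat r$. By \eqref{eq:good},
\[
 \log\frac{\lambda(u,v)}{\lambda(u_R,v)}\le\frac{64\epsilon}{\eta_0}\log\frac{\hat r}R\le\frac18\log\frac{\hat r}R.
\]
Integration in $v$ gives $\hat r-r\le\frac R2(\hat r/R)^{1/8}\le\hat r/2$. By continuity, $r\ge\hat r/2$ in the whole strip, and hence $\lambda(u,v)/\lambda(u_R,v)\le(2r(u,v)/r(u_R,v))^{1/8}$. Between $\{u=u_R\}$ and a quiet point, $k\le\eta/(1-\eta)\le1/8$. This proves the first claim of (a), and \eqref{eq:duhamel} follows from \eqref{eq:y}.

Parametrize the past of the ray through $P$ by $s=\log(r'/r)$. By (a) and Lemma~\ref{lem:buchdahl},
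\[
 \int_0^s|\zeta|^2\dd s'=\log\frac{\kappa(s)}{\kappa(0)}\le C+\frac s8.
\]
The equation for $\lambda\theta$ and \eqref{eq:monotone} now give $|\theta(s)|\le2|\theta(0)|+C(1+s)$. We also have $|\cS|\le C(1+|\theta|^3)$. Apply \eqref{eq:duhamel} with $P'$ on $\{u=u_1\}$, where $|y|\le C_*$ and $r'\ge r_1/2$. For small $R$ we obtain
\begin{equation}\label{eq:cubic}
 |y|\le C(1+|\theta|^3)\qquad\text{at every quiet point}.
\end{equation}
On the segment in (b), $\int|\theta|^2\dd r/r\le2\eta/\eta_0$ by \eqref{eq:mass}. Since $X\theta=y-\theta$, \eqref{eq:cubic} gives
\[
 |X\log(1+|\theta|^2)|\le C(1+|\theta|^2).
\]
So $\log(1+|\theta|^2)$ has bounded mean and bounded variation on the segment. Thus $\theta$, $y$ and $X\theta$ are bounded by $C$. It follows that $\sup|\theta|^3\le C\int|\theta|^2\dd r/r\le C\eta$. The bound on $\cS$ follows from \eqref{eq:y} and \eqref{eq:negligible}.
\end{proof}

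We now fix $\eta$ as a universal constant, so small that $C\eta^{2/3}\le1/2$ for the constants in \eqref{eq:iterate} and \eqref{eq:absorb} below. The next proposition is the central step. It excludes concentration at all scales below a good scale.

\begin{proposition}\label{prop:concentration}
There is a universal $\epsilon_0\in(0,1/5]$, with $\epsilon_0\le\eta_0/512$, such that the following holds. If \eqref{eq:negligible} holds and $R$ is a sufficiently small $\epsilon_0$-good scale, then $\mu<\eta$ on $\cP_R\cap\{x\ge3R/4\}$.
\end{proposition}

\begin{proof}
Suppose not. Then for every large $n$ there are a solution satisfying \eqref{eq:negligible} and a $(1/n)$-good scale $R\le1/n$, small enough for Lemma~\ref{lem:quiet}, for which the conclusion fails. We omit the index $n$. We write $o(1)$ for quantities that tend to zero as $n\to\infty$ with all other parameters fixed.

\smallskip\noindent\emph{Step 1: the largest scale of concentration.}
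Call a point of $\cP_R$ concentrated if $\mu\ge\eta$ there. By monotonicity, $m\le R/n$ on $\cP_R$, so concentrated points have $r\le2R/(n\eta)$. Start with a concentrated point $P$ with $x(P)\ge3R/4$, and consider the strip
\[
 \cW=\cP_R\cap\bigl\{x(P)-\sqrt{R\,r(P)}\le x\le x(P)\bigr\}.
\]
If it contains a concentrated point of radius at least $2r(P)$, replace $P$ by that point and repeat. The process stops. The widths of the strips grow geometrically, so their sum is $o(R)$ and none of them reaches $x=R/2$. Let $P$ be the final point and $\ell=r(P)=o(R)$. All points of $\cW$ with $r\ge2\ell$ are quiet.

Introduce the coordinates
\[
 \rho=\frac r\ell,\qquad t(v)=\frac1\ell\int_v^{v(P)}\lambda|_{r=2\ell}\dd v'.
\]
By Lemma~\ref{lem:quiet}(a), the range of $t$ on $\cW$ has length at least $\frac12(R/\ell)^{3/8}$, which tends to infinity. So every window
\[
 \cW(T,L)=\{0\le t\le T,\ L^{-1}\le\rho\le L\}
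\]
lies in $\cW$ for large $n$. Since $|k|\le C$, the derivative $|\dd t/\dd\rho|$ along outgoing rays in a window is bounded in terms of $L$. Thus outgoing segments with a bounded range of $\log\rho$ that end in a given window stay in a larger fixed window.

We divide $u,v,r,m$ by $\ell$, so that $r=\rho$. The terms estimated in \eqref{eq:negligible} are scale invariant and carry a factor $o(1)$. An estimate holds \emph{eventually} if, for all $T$ and $L$, it holds on $\cW(T,L)\cap\{\rho\ge4\}$ for all large $n$. The constants $C$ do not depend on $T$ or $L$.

\smallskip\noindent\emph{Step 2: there is no incoming radiation.}
The bounds of Lemma~\ref{lem:quiet}(b) hold eventually. Suppose that $|\theta|\le c_1\rho^{-3/4}+c_2$ eventually, with $c_2>0$. Apply \eqref{eq:duhamel} with $P'$ at a radius $L'$. The boundary term is at most $C(\rho/L')^{3/4}$, and $L'$ is arbitrary. Hence $|y|\le C\eta^{2/3}(c_1\rho^{-3/4}+c_2)$ eventually. Integrating $X(r\theta)=ry$ from $\rho=4$ gives
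\begin{equation}\label{eq:iterate}
 |\theta|\le C\rho^{-1}+C\eta^{2/3}(c_1\rho^{-3/4}+c_2)\qquad\text{eventually}.
\end{equation}
Starting from $c_1=0$ and iterating, we keep $c_1$ bounded and make $c_2$ arbitrarily small. Thus $|\theta|\le C\rho^{-3/4}$ eventually.

By \eqref{eq:mass}, on every window and for large $n$,
\begin{equation}\label{eq:finite-mass}
 m\le C,\qquad \frac\mu{1-\mu}\le C\min(1,\rho^{-1}).
\end{equation}
Consequently $|\cS|\le C\rho^{-7/4}$ eventually. Let $Y_0=r|\nu|^{-1}\partial_u$. By \eqref{eq:negligible}, $Y_0\phi=-\zeta+o(1)$, and $Y_0\alpha=k\theta+o(1)$ wherever $\theta$ is bounded. With \eqref{eq:duhamel} this gives
\[
 |X\alpha|+|Y_0\alpha|\le C\rho^{-7/4}\qquad\text{eventually}.
\]

Fix a window $\cW(T,L)$. By \eqref{eq:finite-mass}, $|\dd\rho/\dd t|\le C$ on outgoing rays in $\{\rho\ge2\}$. So, for $L'\gg T+L$, the outgoing ray through the point $t=0$, $\rho=L'$ stays in $\{\rho\ge L'/2\}$ for $0\le t\le T$. Let $\phi_*$ be the value of $\alpha$ at that point, and set
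\[
 a=\alpha-\phi_*,\qquad \varphi=\phi-\phi_*=a-\theta,\qquad f=\rho\varphi.
\]
Integrating along this outgoing ray and then along ingoing rays, we find that
\begin{equation}\label{eq:decay}
 |a|\le C\rho^{-7/4},\qquad |\varphi|+|\theta|\le C\rho^{-3/4}
 \qquad\text{on }\cW(T,L)\cap\{\rho\ge4\}.
\end{equation}
On ingoing rays $\int|\zeta|^2|\dd\rho|\le2m/\eta_0\le C$. So, by \eqref{eq:si-wave}, $\varphi$ and $\theta$ are bounded on the whole window, uniformly in $n$. Therefore, on the whole window,
\begin{equation}\label{eq:f}
 \partial_vf=\lambda a,\qquad
 \partial_u\partial_vf=-Wf+o(1)\lambda|\nu|,\qquad
 W:=\frac\mu{1-\mu}\frac{\lambda|\nu|}{\rho^2}\ge0.
\end{equation}
We also write $\partial_uf=\nu\omega$, so that $\omega=\varphi+\zeta+o(1)$.

\smallskip\noindent\emph{Step 3: an interval with little outgoing radiation.}
Let $\rho_0\in(0,\eta/2)$ be small. By \eqref{eq:finite-mass}, there is $\Lambda=\Lambda(\rho_0)>2$ such that $\lambda$ changes by at most a factor $\Lambda-1$ along ingoing rays in the part $\{\rho\ge\rho_0\}$ of any window, for large $n$. Let $L$ be large and $J=\lceil L^{5/4}\rceil$.

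Let $B_0$ be the point with $\rho=L$ on the ingoing ray through $P$. Given $B_{j-1}$, follow its ingoing ray to the past up to the point $B_j'$ with $\rho=\Lambda L$. Then follow the outgoing ray through $B_j'$ to the past up to the point $B_j$ with $\rho=L$. For $j\le J$ this path lies in a window independent of $n$. We enlarge that window to contain $\rho=\rho_0$ and use it to define $\phi_*$.

Consider $E=2m+\rho|\varphi|^2$. By \eqref{eq:mass}, \eqref{eq:finite-mass} and \eqref{eq:decay}, for large $n$,
\begin{align*}
 \frac{\dd E}{\dd\rho}&=|a|^2-\mu|\theta|^2+o(1)\le C\rho^{-7/2}
 &&\text{on }B_jB_j',\\
 \frac{\dd E}{\dd\rho}&\ge|\omega|^2-(\mu+o(1))|\omega-\varphi|^2-o(1)
 \ge\tfrac12|\omega|^2-C\rho^{-5/2}
 &&\text{on }B_{j-1}B_j'.
\end{align*}
With $I_j=\int_{B_{j-1}B_j'}|\omega|^2\dd\rho$, it follows that
\[
 E(B_j)\ge E(B_{j-1})+\tfrac12I_j-CL^{-3/2}.
\]
We have $E\le C$ on the path, $E(B_0)\ge2m(P)\ge\eta$, and $E-2m\le CL^{-1/2}$. Summing over $j$, we find an index $j\le J$ such that
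\begin{equation}\label{eq:tooth}
 I_j\le CL^{-5/4},\qquad 2m(B_{j-1})\ge\eta-CL^{-1/4}.
\end{equation}
Put $q=f(B_j')$. By \eqref{eq:decay}, \eqref{eq:tooth} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:oscillation}
 |f-q|\le\xi:=C\Lambda^{1/2}L^{-1/8}\qquad\text{on }B_jB_j'\cup B_{j-1}B_j'.
\end{equation}

\smallskip\noindent\emph{Step 4: propagation toward the center.}
Write $B_j=(u',v'')$ and $B_j'=(u',v')$. Let $P_0=(u'',v'')$ be the point with $\rho=\rho_0$ on the ingoing ray through $B_j$, and let $\cR=[u',u'']\times[v'',v']$. The top corner $P_2=(u'',v')$ has
\[
 \rho(P_2)\ge\frac{\rho(B_j')-\rho(B_j)}{\Lambda-1}=L.
\]
So the edges $\{u=u'\}$ and $\{v=v'\}$ of $\cR$ lie in the set where \eqref{eq:oscillation} holds, and $m(P_2)\ge m(B_{j-1})$. Integrating \eqref{eq:f} from these edges gives, for large $n$,
\[
 f=q+h+\cK f,\qquad |h|\le3\xi,\qquad
 (\cK f)(u,v)=\int_{u'}^u\int_v^{v'}Wf\dd\tilde v\dd\tilde u.
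\]
The Volterra operator $\cK$ preserves positivity. Hence $\Psi=\sum_{i\ge0}\cK^i1$ satisfies
\begin{equation}\label{eq:volterra}
 1\le\Psi\le e^{\cK1},\qquad |f-q\Psi|\le3\xi\Psi.
\end{equation}
On the edge $P_0P_2$ we have $\int|\theta|^2\dd\rho\le2m/\eta_0\le C$. Integrating $X\varphi=\theta$ inward from $\rho=4$ gives $|f(P_0)|\le C\rho_0^{1/2}$. Since $\Psi(P_0)\ge1$, \eqref{eq:volterra} implies $|q|\le3\xi+C\rho_0^{1/2}$. Therefore
\[
 |f|\le\xi'\Psi\quad\text{on }\cR,\qquad \xi':=6\xi+C\rho_0^{1/2}.
\]

Let $P_1$ be the point of $P_0P_2$ with $\rho=\eta/2$, and let $\cR_1$ be the part of $\cR$ where $v\ge v(P_1)$. In $\cR_1$, $\lambda$ changes by at most a universal factor along ingoing rays. By \eqref{eq:finite-mass},
\[
 \int_{u'}^{u''}W(u,v)\dd u\le C\,\frac{\lambda(u'',v)}{\rho(u'',v)^2}\qquad(v\ge v(P_1)).
\]
Thus $\cK1\le C$ and $|f|\le C\xi'$ on $\cR_1$. Integrating \eqref{eq:f} in $u$ and using \eqref{eq:decay} on $\{u=u'\}$, we obtain $|a|\le CL^{-7/4}+C\xi'\rho^{-2}$ on $P_1P_2$. Hence
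\[
 |\theta|=|a-f/\rho|\le CL^{-7/4}+C\xi'\rho^{-1}\qquad\text{on }P_1P_2.
\]
By \eqref{eq:mass} and \eqref{eq:tooth},
\[
 2m(P_1)\ge\eta-CL^{-1/4}-C\Lambda L^{-5/2}-C\xi'^2-o(1).
\]
Choose first $\rho_0$ small, then $L$ large, and then $n$ large. The right side exceeds $\eta/2=\rho(P_1)$. This contradicts $\mu(P_1)<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blueshift}]
Suppose that one of the two conclusions fails. Then \eqref{eq:negligible} holds by Lemma~\ref{lem:negligible}, and $\kappa\ge c_*r^{\epsilon_0}$ at a sequence of points of $\{v=v_*\}$ tending to $\cO$.

On this cone put $s=\log(r_1/r)$ and $I(s)=\int_0^s\mu\dd s'$. Since $\mu\le k+b$ and $\lambda\ge\eta_0\kappa$, we have $I(s)\le C_*+\log(1/\kappa)$. So $I(s)-2\epsilon_0s$ is unbounded below. There are therefore arbitrarily large $s$ at which it attains its minimum over $[0,s]$. Each such $s$ gives an $\epsilon_0$-good scale.

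By Proposition~\ref{prop:concentration}, there is $u_2<v_*$ such that all noncentral points of the triangle $\cP\cap\{u\ge u_2\}$ are quiet. Lemma~\ref{lem:quiet}(b) applies at each of them. For $u'<v_*$ let
\[
 \mathcal Y(u')=\sup\{r^{-1/2}|y|:\ (u,v)\in\cP,\ u_2\le u\le u'\}.
\]
This is finite because $\partial_v\alpha$ is continuous. Integrating $X(r\theta)=ry$ from the center gives $|\theta|\le\mathcal Y(u')r^{1/2}$ for $u_2\le u\le u'$. Then \eqref{eq:duhamel}, with $P'$ on $\{u=u_2\}$, yields
\begin{equation}\label{eq:absorb}
 \mathcal Y(u')\le4\mathcal Y(u_2)+C\eta^{2/3}\mathcal Y(u')+C.
\end{equation}
Hence $|\theta|\le C_*r^{1/2}$ on the triangle. It follows that $\mu+|k|\le C_*r$. By \eqref{eq:si-geometry} and \eqref{eq:si-wave}, $\log\lambda$ and $\alpha$ are bounded. The solution is thus $(H,1/2)$-bounded for some $H$, and Lemma~\ref{lem:continuation} gives $\cO\in\cQ$, a contradiction.
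\end{proof}

\section{Formation of trapped surfaces}\label{sec:trapping}

We now show that a polynomial blueshift turns a small oscillation of the data into a trapped sphere. The criterion below involves only one ingoing ray and a short segment of the initial cone. On that cone $\Theta=r\phi_0'$.

\begin{proposition}\label{prop:trapping}
Given $H\ge1$, $V$ and $\ee$, there is $K_0>0$ with the following property. Let $0<R\le1$ and $0<K\le\min(K_0,R^{\epsilon_0})$, and put $\delta=RK^{1/2}$. Suppose that $(u_0,v_0)\in\cQ$ satisfies
\[
 H^{-1}\le v_0\le H,\qquad \tfrac12R\le r(u_0,v_0)\le2R,\qquad
 \tfrac12K\le\kappa(u_0,v_0)\le2K.
\]
Suppose also that $|\phi|+|\Theta|+|Q|+\kappa\le H$ on $\{0\}\times[v_0,v_0+\delta]$, and that
\begin{equation}\label{eq:pulse}
 \inf_{z\in\mathbb C}\frac1\delta\int_{v_0}^{v_0+\delta}|\Theta(0,v)-z|^2\dd v\ge K^{2/5}.
\end{equation}
Then $\cQ$ contains a trapped sphere in $\cR=[0,u_0]\times[v_0,v_0+\delta]$.
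\end{proposition}

\begin{proof}
Suppose not. Then $\cR\subset\cQ$ by Lemma~\ref{lem:extension}, and on $\cR$ we have $0\le\lambda\le\kappa\le H$ and $0\le\mu\le1$. Reparametrize $u$ so that $\nu=-1$ on $\{v=v_0\}$. Make a gauge transformation that depends only on $u$ and is trivial at $u=0$, so that $A_u=0$ on this ray.

A hat denotes the value at $(u,v_0)$, and $\Delta h=h-\hat h$. Put $w=\delta/R=K^{1/2}$. We write $\lesssim$ for an inequality up to a factor $C(\log(1/K))^C$, with $C$ depending on $H,V,\ee$. Any such factor times $w^{1/2}$ is small when $K_0$ is small.

We start on the ray $\{v=v_0\}$. Since $K\le R^{\epsilon_0}$, we have $\int\dd u/\hat r\lesssim1$. By \eqref{eq:geometry} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ray}
 \int_0^{u_0}\bigl(1+|\hat Z|+|\hat Z|^2\bigr)\frac{\dd u}{\hat r}\lesssim1,\qquad |\hat\phi|\lesssim1.
\end{equation}
We claim that $|\hat Q|\lesssim\hat r$. Over the part of the ray with radii in $[\hat r,2\hat r]$, the charge varies by $\lesssim\hat r^2$, by \eqref{eq:maxwell} and \eqref{eq:ray}. If $2\hat r>v_0$, the claim follows from the initial bound. Otherwise $\int_{\hat r}^{2\hat r}Q^2r^{-2}\dd r\le2\hat r$ by \eqref{eq:mass}, so $|Q|\le2\sqrt2\,\hat r$ at some point of that part, and the claim again follows.

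Next we estimate across the strip. We have $0\le\Delta r\le H\delta\lesssim w\hat r$, and \eqref{eq:CS} gives $\int|\Theta|\dd v\lesssim w^{1/2}\hat r$. Hence $|\phi|\lesssim1$ and $|Q|\lesssim\hat r$ on $\cR$. In particular $r^2U$, $V'$ and $V''$ are $\lesssim1$. By \eqref{eq:geometry}, \eqref{eq:maxwell} and \eqref{eq:wave},
\[
 |\Delta\nu|\lesssim w,\qquad |A_u|\lesssim\delta/\hat r,\qquad
 |\Delta Z|\lesssim w\bigl(1+\sup_\cR|\Theta|\bigr).
\]
Integrating the equation for $\Theta$ and using \eqref{eq:ray} gives $\sup|\Theta|\lesssim1+w\sup|\Theta|$. Thus
\[
 |\Theta|\lesssim1,\qquad |\Delta Z|+|\Delta\phi|+|\Delta Q|/\hat r\lesssim w.
\]
On the initial cone $|\Delta\log\kappa|\lesssim\delta$ by \eqref{eq:constraints}. Integrating the difference of the equation for $\log\kappa$, we obtain $|\Delta\log\kappa|\lesssim w$ on $\cR$. Then \eqref{eq:mass} gives $\hat\kappa|\Delta m|\lesssim\delta$, so $\hat\kappa|\Delta\mu|\lesssim w$. As $\lambda=\kappa(1-\mu)$, it follows that $|\Delta\lambda|\lesssim w$.

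Inserting these bounds in \eqref{eq:wave} gives $|\partial_u\Delta\Theta|\lesssim w(1+|\hat Z|)/\hat r$. By \eqref{eq:ray},
\[
 |\Delta\Theta(u_0,v)-\Delta\Theta(0,v)|\lesssim K^{1/2}.
\]
So $\Theta(u_0,\cdot)$ differs from $\Theta(0,\cdot)$ by a constant and by an error much smaller than $K^{1/5}$. By \eqref{eq:pulse}, $\int|\Theta(u_0,v)|^2\dd v\ge\frac14\delta K^{2/5}$. Since $\kappa\le4K$ on $\{u=u_0\}\cap\cR$,
\[
 2m(u_0,v_0+\delta)\ge\frac{\delta K^{2/5}}{16K}=\frac R{16}K^{-1/10}.
\]
For small $K$ this exceeds $3R\ge r(u_0,v_0+\delta)$, which contradicts $\mu\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:instability}]
By Theorem~\ref{thm:blueshift}, there are points $(u_n,v_n)\in\cP$, with radii $R_n>0$ and values $K_n$ of $\kappa$, such that $K_nR_n^{-\epsilon_0}\to0$. Then $K_n\to0$. Since $\kappa$ is positive and continuous on $\cP$, the points tend to $\cO$. We discard finitely many of them, so that $R_n\le1$ and $K_n\le R_n^{\epsilon_0}$.

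Fix a real $\chi\in C_c^\infty(0,1)$ with $\int(\chi')^2=4$, and define
\[
 \delta_n=R_nK_n^{1/2},\qquad
 \chi_n(r)=\frac{K_n^{1/5}\delta_n}r\,\chi\Bigl(\frac{r-v_n}{\delta_n}\Bigr).
\]
With $\beta=\epsilon_0/10$, both norms \eqref{eq:norms} of $\chi_n$ are at most a constant times
\[
 K_n^{1/5}\delta_n^{-\beta}\le K_n^{1/5-\beta/2-\beta/\epsilon_0}\longrightarrow0.
\]

Let $\tilde Q$ and $\tilde m$ be the initial charge and mass of $\phi_0+\chi_n$. They agree with $Q_0$ and $m_0$ for $r\le v_n$, and differ from them by $O(\delta_n)$ on $[v_n,v_n+\delta_n]$. Beyond this interval $\tilde Q-Q_0$ is constant, and
\[
 (\tilde m-m_0)'=-r|\phi_0'|^2(\tilde m-m_0)+\frac{\tilde Q^2-Q_0^2}{2r^2}.
\]
The last term has integral norm $O(\delta_n)$, because $\int Q_0^2r^{-2}\dd r\le2M$. So $\tilde m-m_0=O(\delta_n)$ uniformly. Since $\sup2m_0/r<1$ and $v_n\to v_*>0$, we have $\phi_0+\chi_n\in\cD$ for large $n$.

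On $[v_n,v_n+\delta_n]$, the initial value of $\Theta$ for $\phi_0+\chi_n$ equals a constant plus
\[
 K_n^{1/5}\chi'\Bigl(\frac{r-v_n}{\delta_n}\Bigr)+O(\delta_n).
\]
As $\chi'$ has mean zero, the left side of \eqref{eq:pulse} is at least $2K_n^{2/5}$ for large $n$. The other initial bounds in Proposition~\ref{prop:trapping} hold strictly, with $H$ independent of $n$. All these conditions persist under small perturbations in the H\"older norm.

The developments of $\phi_0+\chi_n$ and $\phi_0$ agree on the compact untrapped set $\{0\le u\le u_n,\ u\le v\le v_n\}$. By Lemma~\ref{lem:stability}, for all data in a H\"older neighborhood of $\phi_0+\chi_n$, the point $(u_n,v_n)$ lies in the development and has $r\in[R_n/2,2R_n]$ and $\kappa\in[K_n/2,2K_n]$. Once $K_n\le K_0$, Proposition~\ref{prop:trapping} gives a trapped sphere for all these data.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wcc}]
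Let $\mathcal U\subset\cD$ be open for one of the norms \eqref{eq:norms}, and suppose that it contains some $\phi_0\in\cN$. By Proposition~\ref{prop:complete} and Theorem~\ref{thm:instability}, $\mathcal U$ contains some $\phi_0+\chi_n$ together with a neighborhood of data that form trapped spheres. By Proposition~\ref{prop:complete}, this neighborhood does not meet $\cN$. Hence $\cN$ is nowhere dense. The functions $\chi_n$ are real, smooth and compactly supported, so the argument also applies within each of the stated classes.
\end{proof}

\section{Discussion}\label{sec:discussion}

The regularity of the data is essential in Theorem~\ref{thm:blueshift}. For each $\gamma\in(0,1/3)$, Christodoulou's self-similar naked singularities \cite{C94} have $\kappa$ comparable to $r^\gamma$ on the past light cone, and their data are only of class $C^{1,\gamma/(1-\gamma)}$. Thus no universal rate holds over all H\"older classes. These data do not belong to $\cD$, so their stability \cite{Zheng,SZ} is consistent with Theorem~\ref{thm:wcc}.

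Although our data and perturbations can be smooth, the topology in Theorem~\ref{thm:wcc} is weaker than the $C^2$ topology. We have not estimated $\beta$, and censorship in the $C^2$ or $C^\infty$ topology is not proved here. It would be interesting to find the optimal blueshift exponent for singularities arising from smooth data.

Our genericity statement is topological. It does not give the positive codimension obtained in \cite{C99,AT} for rough perturbations of massless fields. It also concerns only singularities visible from infinity, and does not exclude a Cauchy horizon emanating from the center inside a black hole. For massive fields, a natural step toward both questions would be to show that the blueshift in Theorem~\ref{thm:blueshift} always occurs on the past light cone itself, as it does when $V=0$ and $\ee=0$.

Finally, we have posed the data on an outgoing cone. Theorem~\ref{thm:blueshift} applies to the future of any outgoing cone on which the data lie in $\cD$. We expect the perturbation and stability arguments to carry over to spacelike data such as those of \cite{Yu}, but we have not treated that case.

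\begin{thebibliography}{99}
\small
\bibitem{AT} X.~An and H.~K.~Tan, \emph{A proof of weak cosmic censorship conjecture for the spherically symmetric Einstein--Maxwell-charged scalar field system}, arXiv:2402.16250.
\bibitem{Buc} H.~A.~Buchdahl, \emph{General relativistic fluid spheres}, Phys. Rev. 116 (1959), 1027--1034.
\bibitem{C86} D.~Christodoulou, \emph{The problem of a self-gravitating scalar field}, Comm. Math. Phys. 105 (1986), 337--361.
\bibitem{C87} D.~Christodoulou, \emph{A mathematical theory of gravitational collapse}, Comm. Math. Phys. 109 (1987), 613--647.
\bibitem{C91} D.~Christodoulou, \emph{The formation of black holes and singularities in spherically symmetric gravitational collapse}, Comm. Pure Appl. Math. 44 (1991), 339--373.
\bibitem{C93} D.~Christodoulou, \emph{Bounded variation solutions of the spherically symmetric Einstein-scalar field equations}, Comm. Pure Appl. Math. 46 (1993), 1131--1220.
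\bibitem{C94} D.~Christodoulou, \emph{Examples of naked singularity formation in the gravitational collapse of a scalar field}, Ann. of Math. 140 (1994), 607--653.
\bibitem{C99} D.~Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. 149 (1999), 183--217.
\bibitem{C99b} D.~Christodoulou, \emph{On the global initial value problem and the issue of singularities}, Class. Quantum Grav. 16 (1999), A23--A35.
\bibitem{Cic} S.~Cicortas, \emph{Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in $2+1$ dimensions}, arXiv:2605.19143.
\bibitem{D1} M.~Dafermos, \emph{Spherically symmetric spacetimes with a trapped surface}, Class. Quantum Grav. 22 (2005), 2221--2232.
\bibitem{D2} M.~Dafermos, \emph{On naked singularities and the collapse of self-gravitating Higgs fields}, Adv. Theor. Math. Phys. 9 (2005), 575--591.
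\bibitem{DKM} T.~Duyckaerts, C.~Kenig and F.~Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013), 75--144.
\bibitem{Kom} J.~Kommemi, \emph{The global structure of spherically symmetric charged scalar field spacetimes}, Comm. Math. Phys. 323 (2013), 35--106.
\bibitem{Li} J.~Li, \emph{Interior instability of naked singularities of a scalar field}, preprint, 2025.
\bibitem{LiLi} J.~Li and T.~Li, \emph{Interior gravitational perturbations to naked singularities of a scalar field}, arXiv:2609.15107.
\bibitem{LiuLi} J.~Liu and J.~Li, \emph{A robust proof of the instability of naked singularities of a scalar field in spherical symmetry}, Comm. Math. Phys. 363 (2018), 561--578.
\bibitem{Pen} R.~Penrose, \emph{Gravitational collapse: the role of general relativity}, Riv. Nuovo Cimento 1 (1969), 252--276.
\bibitem{SZ} J.~Singh and W.~Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability}, arXiv:2605.16095.
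\bibitem{VdM} M.~Van de Moortel, \emph{Mass inflation and the $C^2$-inextendibility of spherically symmetric charged scalar field dynamical black holes}, Comm. Math. Phys. 382 (2021), 1263--1341; arXiv:2001.11156.
\bibitem{Yu} X.~Yu, \emph{A construction of Cauchy data for trapped surface formation in the massive Einstein--Klein--Gordon system}, arXiv:2611.14315.
\bibitem{Zheng} W.~Zheng, \emph{Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results}, arXiv:2605.16235.
\end{thebibliography}

\end{document}
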